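\documentclass[aps,prb,twocolumn]{revtex4}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\head}[1]{\begin{center}\textbf{#1}\end{center}}
\newcommand{\stat}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}

\title{\textbf{Stochastic Webs and Accelerator Modes at Every Kick Strength}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that periodically kicked charges in a magnetic field have no
threshold for global chaos at the square, triangular, and hexagonal
resonances. For every nonconstant potential with finitely many harmonics,
every position of the cyclotron-orbit center, and every nonzero kick
strength, there is an infinite stochastic web and there are accelerator modes
in all lattice directions. The statement is false for general real-analytic
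potentials. The proof rests on a rigidity theorem for entire area-preserving
maps, in which periodic points may be arbitrarily degenerate. At the
quasicrystalline resonances, this theorem gives orbits with arbitrarily large
excursions.
\end{abstract}

\maketitle

\head{I. INTRODUCTION}

One-dimensional kicked systems fall into two classes, according to whether the
Kolmogorov-Arnol'd-Moser (KAM) theorem applies to them; see the review by
Dana~\cite{rev}. In the kicked rotor, invariant tori forbid unbounded motion
until the kick strength $k$ passes a threshold $k_{\mathrm c}>0$. The basic
\textquotedblleft non-KAM\textquotedblright\ system is a charge kicked across
a uniform magnetic field. At resonance it is believed to have
$k_{\mathrm c}=0$, with chaotic transport along an infinite
\textquotedblleft stochastic web\textquotedblright~\cite{sw}. Dana and
Amit~\cite{da} extended the model to general potentials $V$ and showed that
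the transport depends strongly on a conserved coordinate $x_{\mathrm c}$ of
the orbit center.

In Sec.~IVA of the review~\cite{rev}, global chaos for all $k$ is reported as
an observation, and accelerator modes are stated to exist for large $k$.
Perturbative analyses of weak kicks are also available~\cite{sw,prk}. The
closest rigorous result that we know is due to J\"ager, Koropecki, and
Tal~\cite{jkt}. They proved that the symmetric sinusoidal kicked Harper map has
a rotation set with interior for all $k\neq0$. This settles the square
resonance with $V(x)=\cos x$ and $x_{\mathrm c}=0$.

Here we establish the web and the accelerator modes for all three crystalline
resonances, all nonconstant trigonometric polynomials $V$, all
$x_{\mathrm c}$, and all $k\neq0$. No parameter value is excluded. As in
Ref.~\cite{jkt}, we use the complex extension of the map and a theorem of
Le~Calvez and Tal~\cite{lct}. The difficulty in the general case is that the
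periodic points cannot be located and may be degenerate. Two classical tools
are then unavailable. One is Ushiki's theorem~\cite{ush}, which forbids
separatrix connections between \emph{hyperbolic} points of entire maps. The
other is Mather's theorem~\cite{mat,oc}, which produces such connections on the
boundary of an invariant region under hypotheses on its fixed points; see
Ref.~\cite{ol} for their joint use on the standard map. We follow the ideas of
both theorems and prove versions that apply at every isolated periodic point.
Our local analysis is related to earlier work on the sectors of degenerate
fixed points~\cite{drr} and on parabolic curves~\cite{lrrs}, but does not
depend on it.

Section~II defines the maps and states the results. In Sec.~III, we describe
the motion near an arbitrary isolated fixed point and exclude separatrix
connections. Invariant regions are treated in Sec.~IV. In Sec.~V, we derive the
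transport results, show that analyticity of $V$ would not suffice, and note a
consequence for the kicked rotor. Section~VI contains the conclusions.

\head{II. WEB MAPS AND MAIN RESULTS}
\head{A. Kicked Charges and their Rotation Set}

In the notation of Ref.~\cite{rev}, the map over one period is
\begin{equation}
u_{t+1}+iv_{t+1}=[u_t+iv_t+kf(x_{\mathrm c}-v_t)]e^{-i\Omega},
\end{equation}
where $f=-\Omega^{-1}dV/dx$. We assume resonance, $\Omega=2\pi l/n$ with $l$
and $n\geq3$ coprime. Eliminating $u$ gives
\begin{equation}
v_{t+1}+v_{t-1}=av_t+g(v_t),
\end{equation}
with $a=2\cos\Omega$ and $g(v)=-k\sin(\Omega)f(x_{\mathrm c}-v)$. In the
linear coordinates $z=(x,y)=(v_{t-1},v_t)$, the web map is therefore
\begin{equation}
M(x,y)=(y,\,-x+ay+g(y)).  \label{M}
\end{equation}
Its linear part $A(x,y)=(y,-x+ay)$ is conjugate to a rotation of order $n$.

In the crystalline cases $n=3,4,6$, $a$ is an integer and $F=M^n$ commutes
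with the translations of $2\pi\Z^2$. The \emph{rotation set}
$\mathcal R(F)$ consists of all limits of the mean velocities
$(F^{j_i}z_i-z_i)/j_i$ with $j_i\to\infty$. It is nonempty, compact, and
convex~\cite{mz1}.

\head{B. Statement of the Results}

\stat{Theorem 1} \emph{Let $n=3$, $4$, or $6$, let $V$ be a nonconstant real
trigonometric polynomial, and let $k\neq0$. There is $s_0>0$ such that, for
every $x_{\mathrm c}$, the rotation set of $F=M^n$ contains the disk of radius
$s_0$ about the origin. Moreover, for every $x_{\mathrm c}$:}

(a) \emph{For each $w\in\Z^2\setminus\{0\}$ and each integer
$m>2\pi|w|/s_0$ there is an accelerator mode, $F^mz=z+2\pi w$.}

(b) \emph{There is a hyperbolic periodic point whose unstable manifold crosses
the stable manifolds of all its lattice translates. The closure of this
manifold is an invariant, connected, lattice-periodic set, the stochastic web.
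On it $F$ is topologically mixing, and its complementary cells are disks of
uniformly bounded diameter.}

(c) \emph{The map induced on the torus has positive topological entropy.}
\medskip

Theorem 1 will follow from a statement that involves no periodicity. Call a
map $F$ \emph{admissible} if it is a biholomorphism of $\C^2$ with unit
Jacobian, $F(\R^2)=\R^2$, and the real fixed points of each power $F^m$,
$m\geq1$, are isolated.

\stat{Theorem 2} \emph{Let $F$ be admissible.}

(a) \emph{Every bounded, simply connected, $F$-invariant domain
$U\subset\R^2$ has an irrational prime-end rotation number.}

(b) \emph{The displacements $|F^jz-z|$, with $z\in\R^2$ and $j\in\Z$, are
unbounded.}
\medskip

The prime-end rotation number measures the rotation along the boundary of $U$;
it is recalled in Sec.~IVA.

\head{C. Isolation of the Periodic Orbits}

\stat{Lemma 1} \emph{Let $F$ be a composition of $P\geq1$ maps of the form
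(\ref{M}), with real $a_j$ and nonconstant real trigonometric polynomials
$g_j$. For every $z_*\in\R^2$, the solutions of $F(z)=z+z_*$ in $\C^2$ are
isolated. In particular, $F$ is admissible.}
\medskip

\emph{Proof.} The solutions correspond to the points
$v=(v_0,\dots,v_{P+1})$ of the closed analytic set defined by
\begin{equation*}
v_{j+1}+v_{j-1}-a_jv_j=g_j(v_j),\quad 1\leq j\leq P,
\end{equation*}
and $(v_P,v_{P+1})=(v_0,v_1)+z_*$. Here and below, $C$ denotes various positive
constants. Since $|g_j(v_j)|\geq C^{-1}e^{|\mathrm{Im}\,v_j|}-C$, one has
$\|\mathrm{Im}\,v\|\leq C\log(2+\|v\|)$ on this set. Therefore
\begin{equation*}
\mathrm{Re}\sum_jv_j^2=\|v\|^2-2\|\mathrm{Im}\,v\|^2\to+\infty
\end{equation*}
as $\|v\|\to\infty$ on it. The function $\exp(-\sum_jv_j^2)$ thus attains its
maximum modulus on each irreducible component, and is a nonzero constant there.
The component is then compact, hence a point. The last assertion follows by
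applying this to the powers of $F$, since each map (\ref{M}) is a real
biholomorphism with unit Jacobian. $\square$

\head{III. MOTION NEAR AN ISOLATED FIXED POINT}
\head{A. Centers and Saddles}

Put $\epsilon=1/100$ and let $D_r$ be the closed disk of radius $r$ about $0$.

\stat{Proposition 1} \emph{Let $p$ be a real fixed point of an admissible map
$F$. There are a power $G=F^m$ and a topological chart sending $p$ to $0$, in
which $\Delta=G-\mathrm{id}$ has Lipschitz constant at most $\epsilon$ and
vanishes only at $0$, such that one of the following holds.}

(C) Center. \emph{The chart is affine. For every small $z\neq0$ there is
$J\geq1$ such that $|G^Jz-z|\leq0.8|\Delta(z)|$ and the closed polygon
$z,Gz,\dots,G^Jz,z$ has nonzero winding number about $0$. The polygon shrinks
to $0$ as $z\to0$.}

(S) Saddle. \emph{There is a finite, nonempty family of injective curves
$\varphi:\R\to\R^2$, called branches, with $G\varphi(t)=\varphi(t+1)$. Each
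tends to $p$ as $t\to+\infty$ (incoming) or as $t\to-\infty$ (outgoing).
For some $r>r'>0$ they have these properties.}

(S1) \emph{Their tails, running in $D_r$ between $\partial D_r$ and $0$, are
disjoint and have limiting directions at $0$. Along each tail $|z|$ is strictly
monotone. Incoming and outgoing tails alternate around $0$.}

(S2) \emph{A point $z\neq0$ whose forward (backward) $G$-orbit stays in
$D_{r'}$ lies on an incoming (outgoing) tail.}

(S3) \emph{Each branch lies on an injective holomorphic immersion
$\xi:\C\to\C^2$ of one of two types. In the first, $G\xi(t)=\xi(\lambda t)$,
with $0<\lambda<1$ for an incoming branch and $\lambda>1$ for an outgoing one.
In the second, $G\xi(t)=\xi(t+1)$, and $\xi$ is bounded on every right
half-plane for an incoming branch and on every left half-plane for an outgoing
one.}
\medskip

The proof occupies Secs.~IIIA--IIID. If $p$ is hyperbolic, take $m=2$, so that
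the eigenvalues are positive. By the Hartman-Grobman theorem and a power change
of each coordinate, there is a chart in which $G$ is diagonal with entries
$(1+\epsilon/2)^{\pm1}$. Then (S) holds, with the half-axes as tails. The maps
$\xi$ are the usual entire parametrizations of the complex stable and unstable
manifolds.

If $DF(p)$ is conjugate to an irrational rotation, choose affine coordinates
and $m$ so that $DG(0)$ is the rotation by an angle
$0<\vartheta\leq\epsilon/2$. Let $J$ be the integer nearest to
$2\pi/\vartheta$. As $z\to0$,
\begin{eqnarray*}
|G^Jz-z|&\leq&[\vartheta/2+o(1)]\,|z|,\\
|\Delta(z)|&=&[2\sin(\vartheta/2)+o(1)]\,|z|,
\end{eqnarray*}
and the polygon winds once. Thus (C) holds.

In the remaining case the eigenvalues are roots of unity, and we choose $m$ so
that $DG(0)$ is unipotent. An area-preserving linear change of coordinates
gives $\|DG(0)-I\|\leq\epsilon/20$. This is the degenerate case.

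\head{B. Interpolating Hamiltonian}

Since $0$ is an isolated real zero of the analytic map $\Delta$, the
\L ojasiewicz inequality gives an integer $\kappa\geq2$ with
$|\Delta(z)|\geq C^{-1}|z|^\kappa$ for small real $z$. Fix
\begin{equation*}
\mu=2\kappa+1,\qquad N=10\kappa(\kappa+2).
\end{equation*}
The formal logarithm of a unipotent area-preserving germ is a Hamiltonian
vector field. Truncating it, we obtain a real polynomial $H=O(|z|^2)$ whose
field $X=(H_y,-H_x)$ has nilpotent linear part $DG(0)-I$ and satisfies
\begin{equation}
G(z)=e^X(z)+O(|z|^N)  \label{int}
\end{equation}
for small complex $z$. Here $e^X$ is the time-one map. We work in a disk where
$\|DX\|\leq\epsilon/10$, and decrease its radius $r$ whenever necessary. For
real $z$, Eq.~(\ref{int}) yields
\begin{gather}
|X(z)|\geq C^{-1}|z|^\kappa,\quad|\Delta(z)-X(z)|\leq\epsilon|X(z)|,
\label{est1}\\
|H(Gz)-H(z)|\leq C|z|^N.  \label{est2}
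\end{gather}

For $z\neq0$, consider the square centered at $z$ with half-side $3|X(z)|$ and
one axis along $X(z)$. In it, $X$ differs from $X(z)$ by at most
$\epsilon|X(z)|$. Hence, if
\begin{equation}
|H(z)-h|\leq\epsilon|X(z)|^2,  \label{near}
\end{equation}
the level set $H=h$ crosses the square in a single graph of slope at most
$2\epsilon$. Let $\hat z$ be the point of this graph with the same longitudinal
coordinate as $z$. Then
\begin{equation}
|\hat z-z|\leq2|H(z)-h|/|X(z)|\leq2\epsilon|X(z)|.  \label{proj}
\end{equation}
If $z$ and $Gz$ both satisfy (\ref{near}), then $\widehat{Gz}$ lies on the same
graph. It is ahead of $\hat z$, in the direction of $X$, by an arclength
between $0.9|X(z)|$ and $1.1|X(z)|$. We say that the orbit \emph{follows} the
level curve as long as (\ref{near}) holds.

\head{C. Orbits that Stay near the Fixed Point}

Near $0$, the set $H=0$ consists of $0$ and finitely many, possibly no, Puiseux
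half-branches. The field $X$ is tangent to each of them and asymptotically
radial, so each is incoming or outgoing for the flow. On a small circle the
zeros of $H$ are simple, and the radial component of $X$ is proportional to the
angular derivative of $H$. The two types therefore alternate.

A point $z\neq0$ with $|H(z)|\leq|z|^\mu$ satisfies (\ref{near}) with $h=0$,
and so is attached to a unique half-branch. The points attached to a given
half-branch form its \emph{horn}. In an outgoing horn and in an incoming horn
one has, respectively,
\begin{equation}
|Gz|\geq|z|+\tfrac12|X(z)|,\quad|Gz|\leq|z|-\tfrac12|X(z)|.  \label{rad}
\end{equation}
In the first case, since $N>\mu+\kappa$,
\begin{equation*}
|H(Gz)|\leq|z|^\mu+C|z|^N\leq|Gz|^\mu .
\end{equation*}
An orbit in an outgoing horn thus stays in that horn until it leaves $D_r$,
which it does in finitely many steps.

Now let $z\neq0$ lie in no horn, with $|z|\leq r'\ll r$. Put $h=H(z)$ and
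$R=|h|^{1/\mu}$, so that $|z|<R\leq C|z|^{2/\mu}$. Wherever $|H|\geq|h|/2$, the
distance from $0$ is at least $C^{-1}R^{\mu/2}$, and hence
\begin{equation}
|X|\geq C^{-1}R^{\kappa\mu/2}.  \label{low}
\end{equation}
The length of the algebraic curve $H=h$ in $D_r$ is bounded independently of
$h$. An orbit following it can therefore cover twice this length within
$J_*=C_1R^{-\kappa\mu/2}$ steps, for a suitable constant $C_1$. While the orbit
stays in $D_{3R}$, the change of $H$ over $J_*$ steps is at most
$CR^{N-\kappa\mu/2}$, by (\ref{est2}). Since $N>2\kappa\mu$, this is much
smaller than both $|h|$ and $R^{\kappa\mu}$. By (\ref{low}), condition
(\ref{near}) holds throughout. The orbit thus follows the level curve for $J_*$
steps or until it leaves $D_{3R}$.

\emph{No half-branches.} Then there are no horns, so the set $H=h$ in $D_r$
lies inside $D_R$. Its component through $z$ is a Jordan curve. This curve
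encloses a critical point of $H$, which can only be $0$. The orbit follows it
through a full turn. Choose $J$ so that, at the completion of the turn,
$\widehat{G^Jz}$ is nearest to $z$. It is then within $0.6|X(z)|$ of $z$, and
(\ref{est1}) and (\ref{proj}) give $|G^Jz-z|\leq0.8|\Delta(z)|$. The polygon is
homotopic to the level curve in the punctured disk. This proves (C).

\emph{Half-branches present.} Now the level curve cannot close in $D_r$, since
it would surround $0$ and cross the set $H=0$. The orbit must therefore leave
$D_{2R}$ within $J_*$ steps. Its last point before leaving has modulus at least
$1.9R$ and $|H|\leq1.1R^\mu$, so it lies in a horn. The next step increases the
modulus, so the horn is outgoing, and the orbit goes on to leave $D_r$.

Consequently, a nonzero forward orbit $z_j$ that stays in $D_{r'}$ lies at all
times in one incoming horn, and it tends to $0$. By (\ref{est1}) and
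(\ref{rad}), $|z_i|^\kappa\leq C(|z_i|-|z_{i+1}|)$. Summing (\ref{est2}) over
$i\geq j$ gives $|H(z_j)|\leq C|z_j|^{N-\kappa}$. Then (\ref{proj}) shows that
the distance to the half-branch obeys
\begin{equation}
|z_j-\hat z_j|\leq C|z_j|^{N-2\kappa}.  \label{close}
\end{equation}

\head{D. Complex Branches in the Degenerate Case}

Write an incoming half-branch as $\sigma(s)$, $s>0$, with $\sigma$ analytic at
$0$. After a rotation and a rescaling of $s$, we have
$\sigma(s)=(s^\nu,0)+O(s^{\nu+1})$. On this curve the flow reads
\begin{equation*}
\dot s=-c_0s^{1+d}[1+O(s)],\qquad c_0>0 .
\end{equation*}
Here $d\geq1$, because $DX(0)$ has no nonzero eigenvalue. The variable
$\omega=s^{-d}/(c_0d)$ satisfies $\dot\omega=1+O(|\omega|^{-1/d})$. The time is
thus $t=\omega+o(|\omega|)$ for large $\omega$ with $|\arg\omega|<3\pi/4$. By
Rouch\'e's theorem, this relation can be inverted on a half-plane
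$\mathrm{Re}\,t>t_0$, with $t_0$ large.

We obtain a holomorphic solution $\gamma(t)$ of $\gamma'=X(\gamma)$ on this
half-plane, real for real $t$. Its first component $\gamma_1$ dominates the
second, and
\begin{equation*}
\gamma_1\sim\mathrm{const}\cdot t^{-b},\quad
\gamma_1'\sim\mathrm{const}\cdot t^{-b-1},\quad b=\nu/d .
\end{equation*}
By (\ref{est1}), $b+1\leq\kappa b$. Put $\eta=\eta(t)=|t|^{-b}$. Then
$|\gamma_1'|\geq C^{-1}\eta^\kappa$ and $|t|\leq\eta^{-\kappa}$, and for each
fixed $E\geq2\kappa$,
\begin{equation}
\sum_{j\geq0}\eta(t+j)^E\leq C\eta(t)^{E-\kappa}.  \label{sum}
\end{equation}

Since $DX$ is traceless, the flow linearized along $\gamma$ has the two
solutions
\begin{equation*}
\gamma',\qquad\frac{(0,1)}{\gamma_1'}+\gamma'\int_{t_0+1}^t
\frac{H_{yy}(\gamma)}{\gamma_1'^2}\,dt .
\end{equation*}
They form a matrix $Y(t)$ with $\det Y=1$ and
$\|Y^{\pm1}\|\leq C\eta^{-3\kappa}$. Define $\mathcal E$ by
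\begin{equation*}
G[\gamma(t)+Y(t)\zeta]=\gamma(t+1)+Y(t+1)[\zeta+\mathcal E(t,\zeta)].
\end{equation*}
The map $e^X$ sends $\gamma(t)$ to $\gamma(t+1)$ with derivative
$Y(t+1)Y(t)^{-1}$. For $|\zeta|\leq2\eta^{12\kappa}$, Eq.~(\ref{int}) therefore
gives
\begin{equation*}
|\mathcal E|\leq C\eta^{-3\kappa}(\eta^N+\eta^{-6\kappa}|\zeta|^2)
\leq C\eta^{15\kappa}.
\end{equation*}
By Cauchy's estimate, $\|\partial_\zeta\mathcal E\|\leq C\eta^{3\kappa}$ for
$|\zeta|\leq\eta^{12\kappa}$. Consider the equation
\begin{equation}
\zeta(t)=-\sum_{j\geq0}\mathcal E(t+j,\zeta(t+j))  \label{fix}
\end{equation}
for holomorphic functions with $\sup\eta^{-12\kappa}|\zeta|\leq1$. By
(\ref{sum}), its right-hand side has norm and Lipschitz constant
$O(\eta(t_0)^{2\kappa})$ in this weighted norm. It is thus a contraction on a
sufficiently remote half-plane. The fixed point is real for real $t$, and
$\xi=\gamma+Y\zeta$ satisfies
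\begin{equation}
G\xi(t)=\xi(t+1),\quad|\xi-\gamma|+|\xi'-\gamma'|\leq C\eta^{9\kappa},
\label{xi}
\end{equation}
where the derivative is bounded by Cauchy's estimate on a slightly smaller
half-plane.

Extend $\xi$ to $\C$ by $\xi(t)=G^{-j}\xi(t+j)$. This is possible because $G$
is a biholomorphism of $\C^2$, and the extension is bounded on every right
half-plane. For fixed $t\neq t'$ and $j\to\infty$, Eq.~(\ref{xi}) gives
$\xi'(t+j)\neq0$ and
\begin{equation*}
\xi_1(t'+j)-\xi_1(t+j)\sim(t'-t)\gamma_1'(t+j)\neq0 .
\end{equation*}
Applying $G^{-j}$ shows that $\xi$ is an injective immersion. We take
$\varphi=\xi|_{\R}$. By (\ref{xi}), its tail lies in the horn of $\gamma$, has
the same limiting direction, and has monotone modulus. The outgoing branches are
constructed in the same way from $G^{-1}$. This proves (S1) and (S3).

To prove (S2), let $z_j$ be an orbit as in (\ref{close}) and write
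$\hat z_j=\gamma(t_j)$. By (\ref{int}) and (\ref{close}),
$\gamma(t_{j+1})-\gamma(t_j+1)=O(\eta^{N-2\kappa})$, with $\eta=\eta(t_j)$.
Hence
\begin{equation*}
t_{j+1}-t_j-1=O(\eta^{N-3\kappa}).
\end{equation*}
It follows that $t_j\sim j$, and then that $t_j=t+j+O(\eta^{N-4\kappa})$ for
some real $t$. Thus $z_j=\gamma(t+j)+Y(t+j)\zeta_j$ with
$\zeta_j=O(\eta^{N-7\kappa})$. For large $j$, the sequence $\zeta_j$ is bounded
by $\eta(t+j)^{12\kappa}$ and solves (\ref{fix}) at the points $t+j$. The same
contraction estimate forces $\zeta_j=\zeta(t+j)$. So $z_j$ is on the tail for
large $j$. The preimage of a tail point in $D_{r'}$ is again on the tail, so
$z_0$ is on it too. Backward orbits are treated with $G^{-1}$. This completes
the proof of Proposition 1. $\square$

\head{E. Absence of Separatrix Connections}

The next lemma applies Ushiki's gluing argument~\cite{ush} to both types of
branch.

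\stat{Lemma 2} \emph{For an admissible map, an outgoing branch of a fixed point
meets an incoming branch of the same or another fixed point in an at most
countable set.}
\medskip

\emph{Proof.} Let $\xi^-$ and $\xi^+$ be the immersions in (S3) for the
outgoing and the incoming branch. If the intersection is uncountable, compact
pieces of the two curves have infinitely many common points. The curves then
share a germ.

The germs of smooth complex curves in $\C^2$ form a one-dimensional complex
manifold, which is Hausdorff by the identity theorem. Let $\Sigma$ be its
component containing the shared germ. The natural map $\Sigma\to\C^2$ is
holomorphic and nonconstant, so $\Sigma$ is not compact. Both $\xi^\pm$ lift to
injective holomorphic maps $\C\to\Sigma$. By uniformization, the universal
cover of $\Sigma$ is $\C$. The further lifts to this cover are injective entire
functions, hence onto. Therefore both maps $\C\to\Sigma$ are bijective, and
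$\xi^-=\xi^+\circ\psi$ with $\psi$ affine.

A common multiple of the two powers of $F$ acts in the two parametrizations by
affine maps, which are conjugate by $\psi$. Their common multiplier is at least
$1$ for $\xi^-$ and at most $1$ for $\xi^+$. Both maps are therefore
translations by positive numbers, and so $\psi'>0$. It follows that $\xi^+$ is
bounded on left half-planes as well as on right half-planes. By Liouville's
theorem it is constant, a contradiction. $\square$

\head{IV. INVARIANT REGIONS}
\head{A. Prime Ends and Free Arcs}

We use the standard theory of prime ends; see Chap.~2 of Ref.~\cite{pom}. Let
$U$ be a bounded simply connected domain. A \emph{crosscut} is an open arc in
$U$ whose two ends converge to points of $\partial U$. It divides $U$ into two
sides. A Riemann map identifies the prime ends of $U$ with a circle. If
$F(U)=U$, then $F$ induces an orientation-preserving homeomorphism $\hat F$ of
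this circle, whose rotation number is the one in Theorem 2. The
\emph{principal points} of a prime end $e$ are the limits of chains of crosscuts
shrinking to $e$. They form the cluster set of the conformal radius ending at
$e$, which is connected.

Suppose, contrary to Theorem 2(a), that the rotation number is rational.
Replacing $F$ by a power, we may assume that $\hat F$ has a fixed point. Let $e$
be any such point. Choose a compact connected set $Q\subset U$ that contains the
center of the Riemann map and more than half of the area of $U$. We need the
following observation, which goes back to Cartwright and
Littlewood~\cite{cl}.

\medskip
$(*)$ \emph{If a crosscut $c$ separates $e$ from $Q$, and $G$ is a power of
$F$, then $Gc\cap c\neq\emptyset$.}
\medskip

Indeed, let $O$ be the side of $c$ facing $e$. The sets $O$ and $GO$ intersect.
They have the same area, which is less than half that of $U$. If $c$ and $Gc$
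were disjoint, then either one of $O$ and $GO$ would contain the other together
with an additional open set, or $GO$ would contain the other side of $c$. Both
alternatives contradict the areas.

By $(*)$, every principal point of $e$ is fixed by $F$. Fixed points are
isolated, so there is a single principal point $p$. The conformal radius
$\Lambda$ toward $e$ thus runs from $Q$ to $p$. Take $G$ and the chart at $p$
from Proposition 1, small enough to avoid $Q$.

Call a simple arc $\alpha$ \emph{free} if its endpoints lie outside $U$ and
$\alpha\cap G\alpha\cap U=\emptyset$. Near $0$, the following arcs are free
whenever their endpoints lie outside $U$.

(i) A segment $[z,Gz]$ with $z\neq0$. For $0<s\leq1$, the point
$G(z+s\Delta(z))$ differs from $Gz+s\Delta(z)$ by at most
$\epsilon s|\Delta(z)|$. The segment thus meets its image only at $Gz$.

(ii) A segment from $z\neq0$ of length at most $0.8|\Delta(z)|$. Each of its
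points is displaced by more than this length.

(iii) An arc $\varphi([t,t'])$ of a branch, with $0<t'-t\leq1$.

\stat{Lemma 3} \emph{Let $\Gamma$ be a loop in a small punctured disk about
$0$, with nonzero winding number, composed of finitely many free arcs and
crosscuts of $U$. Then one of these crosscuts, not contained in a free arc,
separates $e$ from $Q$.}
\medskip

\emph{Proof.} The part of a free arc inside $U$ is a union of crosscuts, each
disjoint from its image. The algebraic intersection number of $\Lambda$ with
$\Gamma$ is nonzero, because $\Lambda$ runs from outside the disk to $0$. It is
the sum of the intersection numbers of $\Lambda$ with finitely many crosscuts.
One of these therefore separates $Q$ from the final part of $\Lambda$. Its
endpoints differ from $p$, so neither of its ends is $e$, and it separates $e$
from $Q$. By $(*)$, it is not contained in a free arc. $\square$

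\head{B. Structure of a Fixed Prime End}

Since $\partial U$ is a continuum with more than one point, there are points
$z\notin U$, $z\neq0$, arbitrarily near $0$. In case (C), the polygon of such a
point consists of free arcs of types (i) and (ii), contradicting Lemma 3. So (S)
holds at $p$.

The tails cut the punctured disk into sectors, each with one incoming and one
outgoing side. Near $0$, $G^{\pm1}$ preserves each tail and the orientation, and
hence each sector. For $z$ in a closed sector, the segment $[z,Gz]$ is homotopic
in the punctured disk to a path in that closed sector. This is true on the
tails, which have limiting directions, and it extends by continuity.

Call a sector \emph{full} if its part near $0$ lies in $U$. Call a tail a
\emph{barrier} if it is not contained in $U$. By invariance, a barrier has a
point outside $U$ in every arc $\varphi([t,t+1])$. Fix a small $\rho>0$.

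\emph{Step 1: Both sides of a non-full sector $S$ are barriers. They are joined
in $D_{2\rho}\setminus\{0\}$ by a chain of free arcs homotopic to a path in
$\overline S\setminus\{0\}$.}

Take points of $S\setminus U$ tending to $0$. By (S2), their forward orbits
leave $D_\rho$. Along a subsequence, the first points outside $D_\rho$ converge
to a point $y^+\notin U$. The exit times tend to infinity, so the whole
backward orbit of $y^+$ lies in $D_{2\rho}$. By (S2), $y^+$ is on the outgoing
side of $S$. The backward orbits similarly give a point $y^-\notin U$ on the
incoming side. An orbit segment far along the subsequence, joined to $y^\pm$ by
arcs of type (ii), gives the chain.

In particular, a tail contained in $U$ has full sectors on both sides. At least
one barrier exists, since $U$ contains no punctured neighborhood of $0$. Between
two consecutive barriers, which may coincide, there is thus either one non-full
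sector or a \emph{wedge} $W$, consisting of full sectors and of tails contained
in $U$. Decrease $\rho$ so that $W\cap D_{2\rho}\subset U$ for every wedge, and
put $W_\rho=W\cap\mathrm{int}\,D_\rho$.

\emph{Step 2: A barrier bounding a wedge lies in $\partial U$.}

It lies in $\overline U$. If it met $U$, it would contain a crosscut
$\varphi((t,t'))$ in $\mathrm{int}\,D_\rho$ with $t'-t\leq1$. The iterates $c_j$
of this crosscut toward $0$ are pairwise disjoint crosscuts lying on the
boundary of $W_\rho$. Let $O_j$ be the side of $c_j$ that does not contain
$W_\rho$. Each $c_i$ with $i\neq j$ lies on the other side of $c_j$, so the sets
$O_j$ are pairwise disjoint. They are iterates of one another, because $G$
preserves the wedge near $0$. They therefore have equal positive areas, which is
impossible in the bounded set $U$.

\emph{Step 3: The prime end $e$ is the corner of a wedge.}

Build a loop around $0$ as follows. Cross each non-full sector by its chain from
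Step 1. Cross each wedge along the circle $|z|=\rho$; by Step 2, this arc is a
crosscut. On each barrier, join the two resulting points by arcs of type (iii).
The loop winds once. By Lemma 3, the circular crosscut of some wedge $W$
separates $e$ from $Q$. Its inner side is $W_\rho$, whose boundary consists of
the crosscut, the point $0$, and two barrier arcs. The prime ends on this side
are the points of these two arcs, approached from $W$, and the corner at $0$.
Since its principal point is $0$, the prime end $e$ is the corner.

We conclude that, on either side of $e$, the nearby prime ends are the points of
a tail, on which $G$ acts by $t\mapsto t+1$. In particular, $e$ is an isolated
fixed point of $\hat F$. Nearby prime ends move toward $e$ along an incoming
tail and away from $e$ along an outgoing one.

\head{C. Proof of Theorem 2}

For part (a), take a component of the complement of the fixed-point set of
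$\hat F$. All its orbits run from one endpoint $e^-$ to the other endpoint
$e^+$; these may coincide. By Sec.~IVB, its prime ends near $e^-$ are the points
of an outgoing tail, and those near $e^+$ are the points of an incoming tail. A
common power of $F$ preserves both branches, and its iterates carry each of the
former points into the incoming tail. The two branches thus have uncountably
many common points. This contradicts Lemma 2 and proves (a).

For part (b), suppose that $|F^jz-z|\leq C_0$ for all real $z$ and all $j$, with
$C_0>0$. Let $B$ be the open disk of radius $10C_0$ about the origin. The set
$\bigcup_jF^jB$ is open, bounded, connected, and invariant. Filling its holes
gives an invariant, bounded, simply connected domain $U\supset B$.

The vertical crosscut of $U$ through the origin divides the prime-end circle
into two closed arcs $I_\pm$ with two common points. Follow the horizontal axis
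outward from $(\pm3C_0,0)$ to the first point of $\partial U$. These two
segments define prime ends $e_\pm$. Every iterate of such a segment stays in the
half-plane $\pm x\geq2C_0$ and starts in $B$. Hence
$\hat F^je_\pm\in I_\pm$ for all $j$.

By (a), the rotation number of $\hat F$ is irrational. Both orbits then
accumulate on its unique minimal set, which is infinite. This set would lie in
$I_+\cap I_-$, a contradiction. $\square$

\head{V. TRANSPORT ON STOCHASTIC WEBS}
\head{A. Crystalline Resonances: Proof of Theorem 1}

We use the following theorem of Le~Calvez and Tal~\cite{lct}, also stated in
Sec.~2 of Ref.~\cite{jkt}. Let $F$ lift an area-preserving torus homeomorphism
homotopic to the identity, with zero mean rotation vector. Suppose that all
periodic points of the torus map are contractible and that its fixed points lie
in a topological disk. Then the displacements $|F^jz-z|$ are uniformly bounded.

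Let $F=M^n$, which is admissible by Lemma 1, and suppose that
$\mathcal R(F)=\{0\}$. Then the mean rotation vector vanishes and all periodic
points are contractible. The fixed points on the torus are finite in number, so
they lie in a disk. The displacements are therefore bounded, contradicting
Theorem 2(b). Thus $\mathcal R(F)$ contains a nonzero vector.

The map $M$ commutes with $F$, and $M-A$ is bounded. Hence
\begin{equation*}
F^j(Mz)-Mz=A(F^jz-z)+O(1),
\end{equation*}
and $\mathcal R(F)$ is invariant under $A$. The images of a nonzero vector under
the powers of $A$ span a polygon with $0$ in its interior. By convexity, $0$ is
interior to $\mathcal R(F)$.

The rotation set depends continuously on the map wherever it has
interior~\cite{mz2}. Since $x_{\mathrm c}$ ranges over a circle, a single radius
$s_0>0$ works for all $x_{\mathrm c}$.

The remaining assertions are known consequences of
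$0\in\mathrm{int}\,\mathcal R(F)$. Franks~\cite{fr} proved that if $2\pi w/m$ is
interior to $\mathcal R(F)$, then $F^mz=z+2\pi w$ has a solution; this gives
(a). Addas-Zanata~\cite{az} proved property (b) for every $C^{1+\delta}$
area-preserving torus diffeomorphism whose lift has $0$ interior to its rotation
set. Llibre and MacKay~\cite{lm} proved that a rotation set with interior
implies (c). $\square$

\head{B. Modulated Kicks and Quasicrystalline Resonances}

Lemma 1 allows a different potential at each kick. Suppose that the potentials
are nonconstant trigonometric polynomials repeating with period $P$, and that
$n=3$, $4$, or $6$. The first part of the argument above shows that the map over
$nP$ kicks has $\mathcal R\neq\{0\}$. Some orbits are therefore ballistic. By the
exact relation reviewed in Sec.~IVB of Ref.~\cite{rev}, this covers all
generalized kicked Harper models with such potentials. If $P$ and $n$ are
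coprime, the symmetry argument applies with $A^P$ in place of $A$, and all of
Theorem 1 holds for the map over $nP$ kicks.

For $n=5$ and $n\geq7$ there is no lattice periodicity, but Lemma 1 and Theorem
2 still apply. For every nonconstant trigonometric polynomial $V$, every
$x_{\mathrm c}$, and every $k\neq0$,
\begin{equation}
\sup_{z,\,j}|M^{nj}z-z|=\infty .  \label{qc}
\end{equation}
The motion therefore cannot be confined to invariant cells of bounded size.

\head{C. An Analytic Potential without a Stochastic Web}

Theorem 1 fails if $V$ is only assumed real-analytic. Take $n=4$ and
\begin{equation*}
g(y)=2\arctan(\delta\sin y),\qquad0<\delta<1 .
\end{equation*}
This function has zero mean, so it derives from a periodic analytic potential.
The map is an integrable one of the type studied by Suris~\cite{su}. Put
\begin{equation*}
K(x,y)=\cos x+\cos y+\delta\sin x\sin y .
\end{equation*}
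This function is symmetric in $x$ and $y$, and it equals
\begin{equation*}
\cos y+(1+\delta^2\sin^2y)^{1/2}\cos[x-g(y)/2].
\end{equation*}
Hence $K\circ M=K$.

One has $K\geq0$ when $x$ or $y$ is an even multiple of $\pi$, and $K\leq0$ when
$x$ or $y$ is an odd multiple. Each component of $\{K\neq0\}$ thus lies in a
square of side $2\pi$ and contains a critical point of $K$. At a critical point,
$|\sin x|\leq\delta|\sin y|\leq\delta^2|\sin x|$. The point therefore belongs to
$\pi\Z^2$ and is fixed by $M^4$. So each component is invariant under $M^4$. The
union of the components is dense, and hence no displacement exceeds
$2\sqrt2\,\pi$.

\head{D. A Consequence for the Kicked Rotor}

In the coordinates $(\theta_{t-1},\theta_t)$, the generalized standard map is
(\ref{M}) with $a=2$ and $g=-k\,dV/d\theta$. \emph{For a nonconstant
trigonometric polynomial $V$ and any $k\neq0$, it has no rotational invariant
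circle with rational rotation number.}

Suppose that such a circle has rotation number $l/q$. By Birkhoff's theorem it
is a graph over $\theta$. The map $M^q-2\pi l(1,1)$ is admissible by Lemma 1 and
has fixed points on the lifted graph. The arc between two consecutive fixed
points consists of orbits running from one to the other. Near each endpoint
these orbits stay in an open half-plane bounded by a line through that point,
which excludes (C). By (S2), every point of the arc lies on one of finitely many
outgoing branches and on one of finitely many incoming branches. This
contradicts Lemma 2.

\head{VI. CONCLUSIONS}

For potentials with finitely many harmonics, the relation $k_{\mathrm c}=0$
holds at every crystalline resonance and for every $x_{\mathrm c}$. This
includes the odd potentials, for which the observed transport is exceptionally
slow~\cite{rev,prk}. Accelerator modes require no minimal kick strength, and at
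fixed $k$ their range of velocities does not shrink to zero at any value of
$x_{\mathrm c}$. The underlying reason is that an entire map with isolated
periodic points admits no separatrix connection, however degenerate those points
are.

Our results are topological. They give no numerical bound on $s_0$, they do not
assert that the accelerator modes are stable, and they do not prove that the
diffusion coefficient $D(x_{\mathrm c})$ is positive. In the quasicrystalline
cases, Eq.~(\ref{qc}) gives arbitrarily large excursions, but we have not shown
that a single orbit is unbounded.

\end{document}
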